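\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Wi}{\mathbf{W}}
\newcommand{\im}{\mathsf{i}}
\newcommand{\tor}{\mathbf{1}_{\mathrm{tor}}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}

\title{Lyapunov exponents of the KPZ equation on a torus and on an interval}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the Kardar-Parisi-Zhang (KPZ) equation on a bounded domain, the cumulants of the height grow linearly in time. Their growth rates were predicted by Brunet and Derrida on a torus, and by Barraquand and Le Doussal on an interval. They are the derivatives at zero of the Lyapunov exponent $\Lambda(\gamma)$ of the $\gamma$-th moment of the stochastic heat equation.

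We determine $\Lambda$ in both geometries and for every length. We prove that it is real-analytic, and express it for all real parameters through the top eigenvalue of an explicit operator on Wiener space. On the torus, and on the interval with positive boundary parameters, we then show that $\Lambda$ is given by a nonlinear integral equation for $\gamma$ near zero and for all $\gamma<0$. This yields every cumulant. For large domains we recover the Derrida--Lebowitz scaling function and its open analogues.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

An interface in the \emph{Kardar-Parisi-Zhang (KPZ)} class that grows over a bounded domain eventually forgets its initial shape. From then on its height has Gaussian fluctuations, and the non-Gaussian behavior is found in the large deviations. Derrida and Lebowitz \cite{DL98} computed these for the totally asymmetric exclusion process on a ring, and Derrida and Appert \cite{DA99} argued that the resulting scaling function is universal. Formulas for the asymmetric simple exclusion process (ASEP) were later obtained on a ring \cite{Pro10} and with open boundaries \cite{LM11,GLMV12,LP14}.

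For the solution $h$ of the KPZ equation itself, the large deviations are encoded by the \emph{Lyapunov exponents}
\begin{equation}\label{Eq.Lambda}
\Lambda(\gamma)=\lim_{t\to\infty}t^{-1}\log\E\big[e^{\gamma h(t,x)}\big],\qquad\gamma\in\R.
\end{equation}
When $\gamma$ is a positive integer, $-\Lambda(\gamma)$ is the ground state energy of $\gamma$ attractive bosons, and the Bethe ansatz applies. The cumulants, however, depend on $\Lambda$ near zero. In 2000 Brunet and Derrida \cite{BD00} predicted them on a torus by the replica method, treating the number of bosons as a continuous variable. Barraquand and Le Doussal \cite{BLD25} made the corresponding prediction on an interval, both by replicas and by a formal limit of the ASEP formulas.

As far as we know, rigorous computations have been limited to the first two cumulants. The mean velocity was found in \cite{GK22} for the torus and in \cite{Bar24} for the interval. On the torus, \cite{GK24} proves a central limit theorem, and \cite{DGK23} writes the variance as an expectation over Brownian bridges and finds its order in the length of the domain. Variance bounds on the interval appear in \cite{HDZ25}.

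{\bf Our aim is to compute $\Lambda$, in both geometries and for every length, without replicas.} We do so by studying ensembles of Brownian curves with alternating boundary drifts in a singular limit where points fuse in pairs. Our treatment of this limit resembles the method that Dimitrov, Serio and Yang \cite{DSY26} developed for the pinned half-space Airy line ensemble.

\subsection{The KPZ equation and the integral equation}

We treat the two geometries together.

\begin{definition}\label{Def.KPZ}
Fix $L>0$, and let $I$ be the torus $\R/L\mathbb{Z}$ or the interval $[0,L]$. Let $\xi$ be a space-time white noise. For $f\in C(I)$ we set $h^f_t(x)=\log Z(t,x)$, where $Z$ is the mild solution of
\[
\partial_tZ=\tfrac12\partial_x^2Z+Z\xi,\qquad Z(0,\cdot)=e^f.
\]
On the interval we fix $u,v\in\R$ and impose, in the sense of \cite{CS18,Par19}, the conditions $\partial_xZ=(u-\frac12)Z$ at $0$ and $\partial_xZ=-(v-\frac12)Z$ at $L$. On the torus we put $u=v=0$. We write $\beta=1$, $\tor=1$ for the torus, and $\beta=2$, $\tor=0$ for the interval.
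\end{definition}

\begin{definition}\label{Def.Q}
Let $\Wi$ be the law on $C(I)$ of a standard Brownian motion (interval) or Brownian bridge (torus) started from zero. For $f\in C(I)$ put $[f]=\int_Ie^{f(x)}dx$. For $a,c\in\mathbb{C}$ define operators on $L^2(\Wi)$ by
\begin{equation}\label{Eq.K}
(K_{a,c}F)(g)=\int[g-f]^a\,e^{-cf(L)}F(f)\,\Wi(df),\qquad Q_\gamma=K_{\gamma,-v}K_{\gamma-u-v,v}.
\end{equation}
For $\gamma\in\R$ we let $\lambda(\gamma)$ be the spectral radius of $Q_\gamma$.
\end{definition}

\begin{definition}\label{Def.Eq}
On the interval assume $u,v>0$. For $y\in\R$ set
\[
W(y)=e^{-Ly^2/2}\ \text{ (torus)},\qquad W(y)=e^{-Ly^2}\left|\frac{\Gamma(u+\im y)\Gamma(v+\im y)}{\Gamma(2\im y)}\right|^2\ \text{ (interval)},
\]
and $\kappa(y)=\psi(1+\im y)+\psi(1-\im y)$, where $\psi=\Gamma'/\Gamma$. We write $\av{U}=\frac1{2\pi}\int_\R U(y)dy$ and $(\kappa*U)(y)=\av{\kappa(y-\cdot)U}$. Let $\mathcal{X}$ be the Banach space of continuous functions with finite norm $\sup_ye^{|y|}|U(y)|$. We consider the equation
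\begin{equation}\label{Eq.TBA}
U=\log\big(1+zWe^{\kappa*U}\big),\qquad U\in\mathcal{X}.
\end{equation}
\end{definition}

This equation is well posed in the following sense. The proof is in Appendix \ref{SectionA}.

\begin{lemma}\label{Lem.TBA}
\begin{enumerate}
\item[(a)] For complex $z$ near $0$, equation \eqref{Eq.TBA} has a unique solution $U_z$ in the unit ball of $\mathcal{X}$, and it is analytic in $z$.
\item[(b)] For each $P>0$ there is a unique real solution $(z,U)$ with $z>0$ and $\av{U}=P$. It is real-analytic in $P$.
\end{enumerate}
\end{lemma}

\subsection{Main results}

Our first theorem relates $\Lambda$ to the cumulants and large deviations of the height.

\begin{theorem}\label{Thm.Exist}
Fix $L>0$, $f\in C(I)$, $x\in I$ and, on the interval, $u,v\in\R$. The limit \eqref{Eq.Lambda} exists for every $\gamma\in\R$, does not depend on $f$ or $x$, and is jointly real-analytic in $\gamma$ and the boundary parameters. For each $n\ge1$, the $n$-th cumulant of $h_t^f(x)$ equals $t\Lambda^{(n)}(0)+O(1)$ as $t\to\infty$. Moreover, $h^f_t(x)/t$ satisfies a large deviation principle with speed $t$, whose rate function is the Legendre transform of $\Lambda$.
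\end{theorem}

The next theorem is the central result of the paper.

\begin{theorem}\label{Thm.Main}
Consider the torus, or the interval with $u,v>0$. If $U$ is a solution from either part of Lemma \ref{Lem.TBA}, then
\begin{equation}\label{Eq.Main}
\Lambda(\gamma)=-\frac{\gamma}{24}+\frac{1}{2\beta}\av{y^2U},\qquad\text{where }\ \gamma=-\frac1\beta\av{U}.
\end{equation}
This determines $\Lambda(\gamma)$ for all $\gamma$ near $0$ and for all $\gamma<0$.
\end{theorem}

\begin{remark}
On the interval, \eqref{Eq.TBA} and \eqref{Eq.Main} are, up to normalization, the prediction of \cite{BLD25}. On the torus they are the continuum form of the equations in \cite{Pro10}, and they compute the quantities studied in \cite{BD00}. That paper works with a differently written functional equation, which we do not use.
\end{remark}

\begin{remark}
Expanding in $z$ expresses each cumulant through finitely many explicit integrals. The first two are
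\[
\Lambda'(0)=-\frac1{24}-\frac{\av{y^2W}}{2\av{W}},\qquad\Lambda''(0)=\partial_L\left(\frac{\frac12\av{W^2}-\av{W\,\kappa*W}}{\av{W}^2}\right).
\]
\end{remark}

We do not claim that \eqref{Eq.TBA} holds as written for large positive $\gamma$, or when $\min(u,v)\le0$ on the interval. By Theorem \ref{Thm.Exist}, $\Lambda$ is then the analytic continuation of \eqref{Eq.Main}. It is also given by the following formula, which has no restriction on the parameters.

\begin{theorem}\label{Thm.Velocity}
For all $L>0$, $\gamma\in\R$ and, on the interval, $u,v\in\R$,
\begin{equation}\label{Eq.Velocity}
\Lambda'(\gamma)=-\frac1{24}+\frac12\,\partial_L\log\lambda(\gamma)-\frac{\tor}{2L}.
\end{equation}
\end{theorem}

We finally let the domain grow.

\begin{theorem}\label{Thm.LargeL}
Let $L\to\infty$. On the interval suppose $\sqrt L\,u\to\tilde u$ and $\sqrt L\,v\to\tilde v$ with $\tilde u,\tilde v\in(0,\infty]$. Set
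\[
W_\infty(y)=e^{-y^2/2}\ \text{ (torus)},\qquad W_\infty(y)=\frac{y^2e^{-y^2}}{(1+y^2/\tilde u^2)(1+y^2/\tilde v^2)}\ \text{ (interval)},
\]
and define $\mathcal{G}$ parametrically by $g=-\frac1\beta\av{\log(1+zW_\infty)}$ and $\mathcal{G}(g)=\frac1{2\beta}\av{y^2\log(1+zW_\infty)}$. Then
\[
L^{3/2}\Lambda\big(g/\sqrt L\big)+gL/24\to\mathcal{G}(g)
\]
for every $g\le0$, and uniformly for complex $g$ near $0$. In particular, $L^{(3-n)/2}\Lambda^{(n)}(0)\to\mathcal{G}^{(n)}(0)$ for $n\ge2$.
\end{theorem}

\begin{remark}
On the torus $\mathcal{G}$ is the Derrida--Lebowitz function. For fixed $u,v>0$ we get $W_\infty=y^2e^{-y^2}$, which corresponds to the maximal current phase in \cite{LM11,GLMV12}. Up to scaling, this weight is the square of the Fourier symbol of the kernel $R_{22}^{\mathrm{hs};\infty}$ of a pinned pair in \cite{DSY26}, with one factor for each boundary.
\end{remark}

\subsection{Ideas behind the proofs and paper outline}

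The operator $Q_\gamma$ adds two curves to an ensemble of softly avoiding Brownian paths with alternating boundary drifts. At $\gamma=0$ one such pair describes the stationary measure of the open KPZ equation \cite{CK24,BKWW23,BLD22,BCY24}, and half-space versions of these ensembles appear in \cite{DS25,DSY26}. In Section \ref{Section2} we show that $Q_\gamma$ commutes with the KPZ semigroup. It is a continuum counterpart of the commuting matrices that Lazarescu \cite{Laz13} found for ASEP. In Section \ref{Section3} we compute the mean velocity of the interface under the tilt by $e^{\gamma h}$ and identify it with a derivative in $L$, which proves Theorem \ref{Thm.Velocity}.

It remains to find $\lambda$. We have no formula for powers of $Q_\gamma$. If instead the exponent changes by a small amount $s$ from each curve to the next, then Whittaker function identities turn the partition function into an explicit integral. This is done in Section \ref{Section4}. The device of a linearly varying pressure is taken from Spohn's work \cite{Spo20} on the classical Toda chain.

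Section \ref{Section5} treats the limit $s\downarrow0$. On the interval the integrand contains Pfaffians whose entries become singular, and the integration variables fuse into mirror pairs $(y,-y)$. An obstacle of the same kind arises in \cite[Section 6]{DSY26}, where a Pfaffian process becomes doubled. The solution there is to expand the Pfaffian and to integrate the singular factors against the smooth ones, one moment at a time. Our argument begins similarly. In our setting arbitrarily many pairs can fuse, and the resulting clusters interact at first order in $s$. We sum these interactions by a Mayer expansion, as in the physics derivations \cite{MY14,Bou14} of the Nekrasov--Shatashvili limit \cite{NS10}. Only trees survive, and their sum solves \eqref{Eq.TBA}.

Section \ref{Section6} proves Theorems \ref{Thm.Exist}, \ref{Thm.Main} and \ref{Thm.LargeL}.

\section{A commuting operator}\label{Section2}

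Here we show that the top eigenfunction of $Q_\gamma$ is an eigenfunction of the KPZ semigroup, see Lemma \ref{Lem.Eigen}.

\subsection{Notation and moment bounds}

We write $\|f\|$ for the supremum norm and $P_tF(f)=P_t^{u,v}F(f)=\E[F(h_t^f)]$. A function $F$ on $C(I)$ has \emph{degree} $a$ if $F(f+c)=e^{ac}F(f)$ for all constants $c$. Note that \eqref{Eq.K} defines $K_{a,c}F$ on all of $C(I)$, as a function of degree $a$.

We use the following standard facts, see \cite{CS18,Par19,Par22} for the interval and \cite{GK24} for the torus. The process $h^f$ is continuous on $[0,\infty)\times I$, and $e^{h_t^f(y)}=\int e^{f(x)}Z_{0,t}(x,y)dx$. For $s<t$ the propagator $Z_{s,t}$ is continuous and strictly positive on $I^2$, and depends only on the noise in $[s,t]$. Propagators compose as integral kernels, and the fields $Z_{s,t}(x,y)$ and $Z_{s,t}(y,x)$ have the same law. In particular, $h^f$ is increasing in $f$, $h^{f+c}=h^f+c$, and
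\begin{equation}\label{Eq.Duality}
[h_t^f+g]\overset{d}{=}[h_t^g+f].
\end{equation}

\begin{lemma}\label{Lem.Moments}
For all $q,t>0$ there is $C$ such that $\E\big[\sup_{s\le t}e^{q\|h_s^f\|}\big]\le Ce^{q\|f\|}$ for all $f$.
\end{lemma}

\begin{proof}
We use a stopping time argument in the style of \cite{Mue91}. By comparison we may take $f=0$. Let $T_j$ be the first time that $\|h^0_t\|=j$. After $T_j$ the solution stays within distance $j$ of the solution restarted from $0$ at $T_j$. The strong Markov property therefore gives $\mathbb{P}(T_j\le\delta)\le\mathbb{P}(T_1\le\delta)^j$. By continuity we can choose $\delta>0$ with $\mathbb{P}(T_1\le\delta)<e^{-q}$. This proves the claim for $t=\delta$, and the Markov property extends it to all $t$.
\end{proof}

\subsection{Time reversal}

We derive a time reversal identity from ASEP. For a use of time reversal directly in the continuum, see \cite{DGR}.

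Let $\epsilon=L/N$ and $q=e^{-2\sqrt\epsilon}$. Consider ASEP on $N$ sites with occupation variables $\eta_x$, right jump rate $1$ and left jump rate $q$. On the torus the sites form a ring and there are $N/2$ particles. On the interval put $\rho_0=1/(1+q^u)$ and $\rho_1=q^v/(1+q^v)$. Particles enter and leave at site $1$ with rates $\rho_0$ and $q(1-\rho_0)$, and at site $N$ with rates $q\rho_1$ and $1-\rho_1$. The height function satisfies $H(x)-H(x-1)=2\eta_x-1$, and $H(x)$ changes by $-2$ or $+2$ when a particle crosses the bond $(x,x+1)$ to the right or to the left.

\begin{proposition}\label{Prop.ASEP}
There are constants $\tau_\epsilon,a_\epsilon$, independent of $u,v$, with the following property. If $H_0$ is uniform among height functions with $H_0(0)=0$, then $\sqrt\epsilon H_{\tau_\epsilon t}(x/\epsilon)+a_\epsilon t$ converges in law, as a process in $(t,x)$, to $h_t^f(x)$, where $f$ has law $\Wi$ and is independent of the noise.
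\end{proposition}

This is the theorem of \cite{BG97}, see \cite{CT20} for the torus. For the interval it is proved in \cite{CS18,Par19}. We have used the parametrization of \cite{CK24}, where $L=1$; see \cite{Him24} for a general length.

Let $\nu_{u,v}$ be the $\sigma$-finite measure on $C(I)$ that has density $e^{-uf(0)-vf(L)}$ with respect to the image of $\mathrm{Leb}\times\Wi$ under $(c,f)\mapsto c+f$. The map $f\mapsto-f$ sends $\nu_{u,v}$ to $\nu_{-u,-v}$.

\begin{lemma}\label{Lem.Reversal}
For each $t>0$ there is $c_t(u,v)\in(0,\infty)$ such that for all measurable $F,G\ge0$
\begin{equation}\label{Eq.Reversal}
\int G(-f)\,(P_t^{u,v}F)(f)\,\nu_{u,v}(df)=c_t(u,v)\int F(f)\,(P_t^{-u,-v}G)(-f)\,\nu_{u,v}(df).
\end{equation}
In addition, $c_t(u,v)c_t(-u,-v)=1$.
\end{lemma}

\begin{proof}
Let $r(H,H')$ be the jump rates of the height function, let $\pi(H)=e^{-\sqrt\epsilon(uH(0)+vH(N))}$, and put $r^*(H',H)=\pi(H)r(H,H')/\pi(H')$. Under $r^*$ particles jump left with rate $1$ and right with rate $q$. On the interval they enter and leave at site $1$ with rates $q\rho_0$ and $1-\rho_0$, and at site $N$ with rates $\rho_1$ and $q(1-\rho_1)$. Thus $H\mapsto-H$ turns $r^*$ into the rates with parameters $(-u,-v)$. The total jump rates of $r$ and $r^*$ agree on the torus. On the interval they differ by
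\[
(1-q)\big[(\eta_1-\eta_N)+(\rho_0-\eta_1)+(\eta_N-\rho_1)\big]=(1-q)(\rho_0-\rho_1),
\]
which is constant. Hence the transition probabilities over time $\tau_\epsilon t$ satisfy
\[
\pi(H)\,p^{u,v}(H,H')=C_\epsilon\,\pi(H')\,p^{-u,-v}(-H',-H)
\]
for some constant $C_\epsilon$.

Put $f=\sqrt\epsilon H(\cdot/\epsilon)$ and $f'=\sqrt\epsilon H'(\cdot/\epsilon)+a_\epsilon t$. The two sides describe transitions of the rescaled processes from $f$ to $f'$ and from $-f'$ to $-f$, and $\pi(H')$ is a constant multiple of $e^{-uf'(0)-vf'(L)}$. Take bounded continuous $F,G\geq 0$ that vanish when the values at $0$ and $L$ are outside a bounded set. Multiply by $G(-f)F(f')$, sum over $H,H'$, and normalize the counting measures. By Proposition \ref{Prop.ASEP} the two sums converge to the two integrals in \eqref{Eq.Reversal}. Both integrals are positive for suitable $F,G$, so the constant of proportionality converges to a number in $(0,\infty)$. A monotone class argument gives \eqref{Eq.Reversal} in general. Applying it twice gives the last claim.
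\end{proof}

\subsection{The top eigenfunction}\label{Section2.3}

For real $a,c$ the kernel of $K_{a,c}$ lies between $e^{\pm C(1+\|f\|+\|g\|)}$. Thus $Q_\gamma$ is Hilbert--Schmidt with a strictly positive kernel. By Jentzsch's theorem \cite[Section V.6]{Sch74}, $\lambda=\lambda(\gamma)$ is positive and is an algebraically simple eigenvalue, with a positive eigenfunction $\Phi=\Phi_\gamma$. We extend $\Phi$ to $C(I)$ as $\lambda^{-1}Q_\gamma\Phi$, which has degree $\gamma$, and set
\[
\Phi^*=K_{\gamma-u-v,v}\Phi,\qquad m(df)=e^{-vf(L)}\Phi^*(-f)\,\Wi(df).
\]
We scale $\Phi$ so that $\int\Phi\,dm=1$. Since $\Wi$ is symmetric,
\begin{equation}\label{Eq.Phi}
\lambda\Phi(f)=\int[f+g]^\gamma\,m(dg),\qquad\text{and hence}\qquad C^{-1}[f]^\gamma\le\Phi(f)\le C[f]^\gamma.
\end{equation}

\begin{lemma}\label{Lem.Eigen}
The limit \eqref{Eq.Lambda} exists and does not depend on $f,x$. We have $P_t\Phi=e^{t\Lambda(\gamma)}\Phi$, and for every $F\ge0$ of degree $\gamma$
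\begin{equation}\label{Eq.Left}
\int P_tF\,dm=e^{t\Lambda(\gamma)}\int F\,dm.
\end{equation}
\end{lemma}

\begin{proof}
Let $F\ge0$ have degree $\gamma$, and write $K=K_{\gamma-u-v,v}$. Let $\chi\ge0$ be nonzero, continuous and compactly supported in $(0,\infty)$. Integrating over $f(0)$ shows that, for a suitable normalization of $\chi$,
\[
KF(g)=\int\chi([g-f])F(f)\,\nu_{u,v}(df).
\]
Put $G_g=\chi([g+\cdot\,])$. By \eqref{Eq.Duality} and then \eqref{Eq.Reversal},
\begin{equation}\label{Eq.Intertwine}
P_t^{-u,-v}KF(g)=\int F(f)\,(P_t^{-u,-v}G_g)(-f)\,\nu_{u,v}(df)=c_t(u,v)^{-1}KP_t^{u,v}F(g).
\end{equation}
The same identity with $(u,v,\gamma)$ replaced by $(-u,-v,\gamma-u-v)$ applies to $K_{\gamma,-v}$. Together they give $P_tQ_\gamma F=Q_\gamma P_tF$.

By Lemma \ref{Lem.Moments} we have $P_t\Phi\in L^2(\Wi)$. It is an eigenfunction of $Q_\gamma$ with eigenvalue $\lambda$, so it is a multiple of $\Phi$. The factor is multiplicative and locally bounded in $t$, so it equals $e^{t\Lambda}$ for some real $\Lambda$. By \eqref{Eq.Duality} and \eqref{Eq.Phi}, the quantity $e^{-t\Lambda}\E\big[[h_t^f+g]^\gamma\big]$ is bounded above and below by positive constants, uniformly in $t$ and in $g$ with $[g]=1$. Letting $e^g$ tend to $\delta_x$ and using Lemma \ref{Lem.Moments}, we obtain \eqref{Eq.Lambda} with limit $\Lambda$.

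By \eqref{Eq.Intertwine} we have $P_t^{-u,-v}\Phi^*=c_t(u,v)^{-1}e^{t\Lambda}\Phi^*$. Now apply \eqref{Eq.Reversal} to $G=\Phi^*$ and to the function $F(f)\mathbf{1}\{0\le f(0)\le1\}$. In the coordinates $(c,f)$ the measure $\Phi^*(-\cdot)\nu_{u,v}$ is $e^{-\gamma c}dc\,m(df)$, and integrating over $c$ gives \eqref{Eq.Left}.
\end{proof}

\section{The tilted velocity}\label{Section3}

This section proves Theorem \ref{Thm.Velocity}. For a smooth probability density $\varphi$ with compact support in $(0,L)$, define
\[
\rho_\varphi(f;x)=\frac{\varphi(x)e^{f(x)}}{\int\varphi e^f},\qquad F_\varphi(f)=\frac{\int\varphi''e^f}{2\int\varphi e^f}-\frac12\int\rho_\varphi(f;x)^2dx.
\]
The weak form of the stochastic heat equation and It\^o's formula give
\begin{equation}\label{Eq.Ito}
d\log\int\varphi e^{h_t}=F_\varphi(h_t)\,dt+\int\rho_\varphi(h_t;x)\,\xi(dt,dx).
\end{equation}

\subsection{A Brownian identity}

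The constant $-1/24$ comes from the following computation.

\begin{lemma}\label{Lem.24}
Suppose $\varphi$ is supported in $(0,\ell)$, and $f$ is a Brownian bridge on $[0,\ell]$ with $f(\ell)-f(0)=\Delta$. Then $\E[F_\varphi(f)]=\frac{\Delta^2}{2\ell^2}-\frac1{2\ell}-\frac1{24}$.
\end{lemma}

\begin{proof}
First let $f$ be a Brownian motion from $0$ with drift $\theta$, and put $n(x)=\E[e^{f(x)}/\int\varphi e^f]$. By the Cameron--Martin theorem, $n(x)=\E[e^{(\theta+1/2)x}/M_x]$ with $M_x=\int\varphi(y)e^{f(y)+x\wedge y}dy$. The function $A_x=\partial_x\log M_x$ satisfies $\partial_xA_x=A_x(1-A_x)-\varphi(x)e^{f(x)+x}/M_x$. We differentiate twice and undo the change of measure, which turns $A_x$ into $A=\int_x^\ell\rho_\varphi(f;y)dy$. The result is
\[
\varphi(x)n''(x)=\E\Big[\rho_\varphi(f;x)\big((\theta+\tfrac12-A)^2-A(1-A)+\rho_\varphi(f;x)\big)\Big].
\]
Integrate over $x$, using $\int\varphi n''=\int\varphi''n$ and $dA=-\rho_\varphi\,dx$. This gives
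\[
2\E[F_\varphi(f)]=\int_0^1\big((\theta+\tfrac12-A)^2-A(1-A)\big)dA=\theta^2-\frac1{12}.
\]
The two sides of the claimed identity therefore have the same mean when $\Delta$ is normal with mean $\theta\ell$ and variance $\ell$. As $\theta$ is arbitrary, they agree by uniqueness of the Laplace transform.
\end{proof}

\subsection{Proof of Theorem \ref{Thm.Velocity}}

We keep the notation of Section \ref{Section2.3} and put
\[
R(f)=e^{-uf(0)-vf(L)}\Phi(f)\Phi^*(-f).
\]
This function has degree $0$ and is a probability density with respect to $\Wi$. Both $\Phi(f)$ and $\Phi^*(-f)$ are mixtures of functions $[g\pm f]^a$, so they are smooth on $C(I)$. The derivative of $\log\Phi$ is a measure $a(f;x)dx$, and the derivative of $R$ is $r(f;x)dx-R(f)(u\delta_0+v\delta_L)$. The densities $a,r$ are continuous in $x$ and bounded by $e^{C(1+\|f\|)}$. From the degrees,
\begin{equation}\label{Eq.Masses}
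\int a(f;x)dx=\gamma,\qquad\int r(f;x)dx=(u+v)R(f).
\end{equation}
Let $\mathcal{E}F(f)=\frac{d}{dc}F(cf)|_{c=1}$ and $S=\int\mathcal{E}R\,d\Wi$. The proof has four steps.

\step{1} Let $\tilde{\E}$ be the expectation for the process started from $m$ and weighted by $e^{-\Lambda(\gamma)}\Phi(h_1)$. By Lemma \ref{Lem.Eigen} this is a probability measure, under which $h_s-h_s(0)$ has law $R\,\Wi$ for each $s\in[0,1]$. Put $V(\gamma)=\tilde{\E}[h_1(0)-h_0(0)]$. By this stationarity,
\begin{equation}\label{Eq.Y}
\tilde{\E}[Y(h_1)-Y(h_0)]=V(\gamma)
\end{equation}
whenever $Y(f+c)=Y(f)+c$ and $|Y(f)|\le C(1+\|f\|)$.

For $\gamma'\ne\gamma$ take $Y=(\gamma'-\gamma)^{-1}\log(\Phi_{\gamma'}/\Phi_\gamma)$. By Lemma \ref{Lem.Eigen}, the variable $e^{(\gamma'-\gamma)(Y(h_1)-Y(h_0))}$ has $\tilde{\E}$-mean $e^{\Lambda(\gamma')-\Lambda(\gamma)}$. Jensen's inequality gives
\begin{equation}\label{Eq.Subgradient}
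\Lambda(\gamma')-\Lambda(\gamma)\ge(\gamma'-\gamma)V(\gamma).
\end{equation}

\step{2} We claim that for every $\varphi$ as above
\begin{equation}\label{Eq.Vphi}
V(\gamma)=\int R(f)\Big(F_\varphi(f)+\int\rho_\varphi(f;x)a(f;x)dx\Big)\Wi(df).
\end{equation}
Apply \eqref{Eq.Y} to $Y(f)=\log\int\varphi e^f$ and use \eqref{Eq.Ito}. The drift gives the first term. For the stochastic integral we write $\Phi(h_1)$ as in \eqref{Eq.Phi} and use Gaussian integration by parts.

Define $g_s$ by $e^{g_s(x)}=\int Z_{s,1}(x,y)e^{g(y)}dy$. Then $g_s$ is independent of $h_s$ and has the law of $h^g_{1-s}$. Also $[h_1+g]=[h_s+g_s]$, and by the chaos expansion its Malliavin derivative at $(s,x)$ is $e^{h_s(x)+g_s(x)}$. The $\tilde{\E}$-mean of the stochastic integral is therefore
\[
\frac{e^{-\Lambda(\gamma)}}{\lambda}\iint m(df)m(dg)\int_0^1\!\!\int_I\E\Big[\rho_\varphi(h^f_s;x)\,\gamma[h^f_s+g_s]^{\gamma-1}e^{h^f_s(x)+g_s(x)}\Big]dx\,ds.
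\]
Lemma \ref{Lem.Moments} supplies all the required integrability. The integrand has degree $\gamma$ in each of $h_s^f$ and $g_s$. By \eqref{Eq.Left} we may replace them with $f$ and $g$, gaining a total factor $e^{\Lambda(\gamma)}$. The integral over $g$ then produces $\lambda\Phi(f)a(f;x)$, and \eqref{Eq.Vphi} follows.

\step{3} We now localize $\varphi$ and show that
\begin{equation}\label{Eq.VS}
V(\gamma)=-\frac1{24}+\frac{S+2\gamma-u-v-\tor}{2L}.
\end{equation}
Divide $[0,L]$ into $n$ windows of length $\ell=L/n$. Let $\varphi_j$ be a fixed smooth bump, rescaled to a probability density supported inside the $j$-th window. We average \eqref{Eq.Vphi} over $j$ and let $n\to\infty$. By \eqref{Eq.Masses}, the terms containing $a$ converge to $\gamma/L$.

For the other terms let $\E$ denote the mean under $\Wi$. Write $f=f^\circ+\zeta$, where $f^\circ$ is linear on the $j$-th window and equals $f$ outside it. Then $\zeta$ is a Brownian bridge on the window, independent of $f^\circ$. Let $\Delta_j$ be the increment of $f$ over the window, and $\bar F_j=\E[F_{\varphi_j}|f^\circ]$. By Lemma \ref{Lem.24},
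\[
\frac1n\sum_j\E[R\bar F_j]=-\frac1{24}+\frac1{2L}\E\Big[R\Big(\sum_j\Delta_j^2/\ell-n\Big)\Big].
\]
The vector $(\Delta_j/\sqrt\ell)_j$ is a standard Gaussian in dimension $n-\tor$. By integration by parts, the last expectation is $-\tor$ plus the mean derivative of $R$ in the direction of the piecewise linear interpolation of $f$. It thus converges to $S-\tor$.

To treat $F_{\varphi_j}-\bar F_j$ we use Taylor expansions, with errors measured in $L^q(\Wi)$ for every $q$ and uniform in $j$. On the window $f$ oscillates by $O(\ell^{1/2})$, while $\int|\varphi_j''|=O(\ell^{-2})$ and $\varphi_j''$ annihilates linear functions. Hence
\[
F_{\varphi_j}-\bar F_j=\frac12\int\varphi_j''\zeta+O(\ell^{-1}),\qquad R(f)=R(f^\circ)+\int r(f^\circ;x)\zeta(x)dx+O(\ell^2).
\]
The second error bound holds because the second derivative of $R$ in the direction $\zeta$ is at most $e^{C(1+\|f\|)}\int\zeta^2$. The two integrals have orders $\ell^{-3/2}$ and $\ell^{3/2}$. The term $R(f^\circ)$ is orthogonal to $F_{\varphi_j}-\bar F_j$. The covariance of $\zeta$ is the Dirichlet Green function, so $\E[\zeta(x)\int\varphi_j''\zeta]=-\varphi_j(x)$. Since also $r(f^\circ;x)=r(f;x)+O(\ell^{1/2})$, we get
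\[
\E\big[R(F_{\varphi_j}-\bar F_j)\big]=-\frac12\E\int\varphi_j(x)r(f;x)dx+O(\ell^{1/2}).
\]
By \eqref{Eq.Masses} the average over $j$ converges to $-(u+v)/(2L)$. This proves \eqref{Eq.VS}.

\step{4} By Brownian scaling, $K_{a,c}$ is equivalent to the operator with kernel
\[
L^a\Big(\int_0^1e^{\sqrt L(g-f)}\Big)^ae^{-c\sqrt Lf(1)}
\]
on the space for $L=1$. In Hilbert--Schmidt norm this is continuously differentiable in $L$, and it and its $L$-derivative are entire in $(a,c)$. As $\lambda$ is simple, $\lambda$ and $\partial_L\lambda$ are real-analytic in $(\gamma,u,v)$. The operator $2L\partial_L$ acts on the kernel as $2a+\mathcal{E}_f+\mathcal{E}_g$, where the subscript indicates the variable being dilated.

By \eqref{Eq.Phi} we have $mK_{\gamma,-v}(dg)=\lambda e^{vg(L)}\Phi(-g)\Wi(dg)$, and so $mQ_\gamma=\lambda m$. First order perturbation theory now gives
\[
\partial_L\log\lambda=\iint\Big(\varrho_1\,\partial_L\log\big([f-g]^\gamma e^{vg(L)}\big)+\varrho_2\,\partial_L\log\big([g-f]^{\gamma-u-v}e^{-vf(L)}\big)\Big)\Wi(df)\Wi(dg),
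\]
where $\partial_L$ is taken after scaling, and
\[
\varrho_1=\lambda^{-1}e^{v(g-f)(L)}\Phi^*(-f)[f-g]^\gamma\Phi^*(g),\qquad\varrho_2=e^{v(g-f)(L)}\Phi(-g)[g-f]^{\gamma-u-v}\Phi(f).
\]
Both densities have marginals $R(f)$ and $R(-g)$. After integration over $g$, the two terms with $\mathcal{E}_f$ become $R\,\mathcal{E}\log\Phi$ and $R\,\mathcal{E}\log(e^{-vf(L)}\Phi^*(-f))$, whose sum is $\mathcal{E}R$. The terms with $\mathcal{E}_g$ give the same after $g\mapsto-g$. Hence
\[
L\,\partial_L\log\lambda=S+2\gamma-u-v.
\]
By \eqref{Eq.VS}, $V(\gamma)$ equals the right side of \eqref{Eq.Velocity}. In particular $V$ is continuous, and \eqref{Eq.Subgradient} forces $\Lambda'=V$. \qed

\section{Line ensembles with a varying pressure}\label{Section4}

We next recover $\lambda$ from partition functions that can be computed exactly. In this section and the next we assume $u,v>0$ on the interval.

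\subsection{An integral formula}

Let $\mathsf{p}_L(x,x')$ be the kernel of $e^{L\mathsf{H}}$ on $\R^N$, where $\mathsf{H}=\frac12\Delta-\sum_{i<N}e^{x_{i+1}-x_i}$. We recall some properties of the $GL_N$ Whittaker functions $\Psi_\alpha$, $\alpha\in\mathbb{C}^N$. Part (a) below follows from Givental's formula and the Plancherel theorem, see \cite{OC12}. Parts (b) and (c) are due to Stade \cite{Sta02,Sta01}; see \cite{OSZ14} for these forms.

\begin{proposition}\label{Prop.Whittaker}
\begin{enumerate}
\item[(a)] We have $e^{c\sum x_i}\Psi_\alpha(x)=\Psi_{\alpha+(c,\dots,c)}(x)$ and $|\Psi_{\im y}|\le\Psi_0$ for $y\in\R^N$, and
\[
\mathsf{p}_L(x,x')=\frac1{N!}\int_{\R^N}\frac{e^{-L|y|^2/2}\,\Psi_{\im y}(x)\Psi_{-\im y}(x')}{\prod_{i<j}|\Gamma(\im y_i-\im y_j)|^2}\frac{dy}{(2\pi)^N}.
\]
\item[(b)] If all $\mathrm{Re}(\alpha_i+\alpha_j')>0$, then $\int e^{-e^{x_1}}\Psi_\alpha(x)\Psi_{\alpha'}(x)dx=\prod_{i,j}\Gamma(\alpha_i+\alpha_j')$.
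\item[(c)] If $N$ is even, $u>0$ and all $\mathrm{Re}\,\alpha_i>0$, then
\[
\int e^{-e^{x_1}+u\sum(-1)^ix_i}\Psi_\alpha(x)dx=\prod_i\Gamma(u+\alpha_i)\prod_{i<j}\Gamma(\alpha_i+\alpha_j).
\]
\end{enumerate}
\end{proposition}

\begin{definition}
Fix $s>0$ and $k\ge1$, and put $N=\beta k$. We set $a_0(s)=1$ and
\begin{align*}
a_k(s)&=\int e^{-e^{x_1}+s\sum x_i}\,\mathsf{p}_L(x,x)\,dx&&\text{(torus)},\\
a_k(s)&=\iint B_u(x)\,\mathsf{p}_L(x,x')\,B_v(x')\,dx\,dx'&&\text{(interval)},
\end{align*}
where $B_u(x)=\exp\big(-e^{x_1}+\frac s2\sum x_i+u\sum(-1)^ix_i\big)$.
\end{definition}

Let $G_s(y)=\log|\Gamma(1+s+\im y)|^2$. On the torus define
\[
w_s(y)=\Gamma(1+s)e^{-Ly^2/2},\quad g_s(y,y')=G_s(y-y')-G_0(y-y'),\quad D_s=\det\Big[\frac1{s+\im(y_i-y_j)}\Big].
\]
On the interval define $w_s(y)=\Gamma(u+\frac s2+\im y)\Gamma(v+\frac s2-\im y)e^{-Ly^2/2}$ and
\[
g_s(y,y')=G_s(y+y')-G_0(y-y'),\qquad D_s=\Big|\mathrm{Pf}\Big[\frac{y_i-y_j}{s+\im(y_i+y_j)}\Big]\Big|^2.
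\]

\begin{lemma}\label{Lem.Integral}
In both geometries
\begin{equation}\label{Eq.Integral}
a_k(s)=\frac1{N!}\int_{\R^N}D_s(y)\prod_iw_s(y_i)\prod_{i<j}e^{g_s(y_i,y_j)}\frac{dy}{(2\pi)^N}.
\end{equation}
\end{lemma}

\begin{proof}
Insert Proposition \ref{Prop.Whittaker}(a) into the definition of $a_k$, and integrate over the spatial variables by (b) or (c). Fubini's theorem applies since $|\Psi_{\im y}|\le\Psi_0$. Then use $|\Gamma(s+\im y)|^2=e^{G_s(y)}/(s^2+y^2)$. The remaining rational factors are
\[
s^{-N}\prod_{i<j}\frac{(y_i-y_j)^2}{s^2+(y_i-y_j)^2}\ \text{ (torus)},\qquad\prod_{i<j}\frac{(y_i-y_j)^2}{s^2+(y_i+y_j)^2}\ \text{ (interval)}.
\]
They equal $D_s$, by Cauchy's determinant and by Schur's identity $\mathrm{Pf}\big[\frac{\alpha_i-\alpha_j}{\alpha_i+\alpha_j}\big]=\prod_{i<j}\frac{\alpha_i-\alpha_j}{\alpha_i+\alpha_j}$ with $\alpha_j=\frac s2+\im y_j$.
\end{proof}

\subsection{Ratios of partition functions}

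For complex $p$ near $0$ we define, using the analytic continuation of $\lambda$,
\[
z(p)=\frac{1}{\Gamma(p)}\sqrt{\frac{2\pi L}{\lambda(-p)}}\ \text{ (torus)},\qquad z(p)=\frac1{\Gamma(p)\Gamma(p+u+v)\lambda(-p)}\ \text{ (interval)}.
\]
In both cases Theorem \ref{Thm.Velocity} becomes
\begin{equation}\label{Eq.zL}
\partial_L\log z(p)=-\beta\big(\Lambda'(-p)+1/24\big).
\end{equation}

\begin{lemma}\label{Lem.Ratio}
Each $a_k(s)$ extends meromorphically to $s=0$, and $r_k(s)=a_{k-1}(s)/a_k(s)$ is analytic and vanishes there. For each fixed $j\ge0$ we have $r_{k-j}(p/(\beta k))\to z(p)$ as $k\to\infty$, uniformly for complex $p$ near $0$.
\end{lemma}

\begin{proof}
By the Feynman--Kac formula, $a_k$ is an integral over $N$ Brownian paths $x_1,\dots,x_N$ with Lebesgue starting points and weight $\prod_ie^{-[x_{i+1}-x_i]}$. On the torus these are bridges, each carrying a factor $(2\pi L)^{-1/2}$. Put $f_j=-x_{N+1-j}$ and integrate out $f_1,f_2,\dots$ in turn. The integral over each starting point is
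\[
\int_\R e^{-ac}\exp(-e^{-c}M)\,dc=\Gamma(a)M^{-a},
\]
with $a=js$ for even $j$ and $a=js+u+v$ for odd $j$. This gives
\[
a_k(s)=A_k(s)\prod_{j=1}^k\mathsf{c}(\beta js,s),\qquad A_k(s)=\mathsf{l}(\beta ks,s)\,T(\beta(k-1)s,s)\cdots T(\beta s,s)\,1.
\]
On the torus, $\mathsf{c}(p,s)=(2\pi L)^{-1/2}\Gamma(p)$, $T(p,s)=K_{-p,0}$ and $\mathsf{l}(p,s)F=\int F\,d\Wi$. On the interval, with $K'=K_{s-p-u-v,\,v+s/2}$,
\begin{gather*}
\mathsf{c}(p,s)=\Gamma(p)\Gamma(p-s+u+v),\qquad T(p,s)=K_{-p,\,s/2-v}K',\\
\mathsf{l}(p,s)F=\int(1+e^{-g(L)})^{-p}e^{(v-s/2)g(L)}K'F(g)\,\Wi(dg).
\end{gather*}
The operators $T$ and functionals $\mathsf{l}$ are entire in $(p,s)$, and $A_k(0)>0$. This proves the first assertion.

The operator $T(0,0)$ has rank one. It is a positive multiple of $F\mapsto m_0(F)\cdot1$ for a bounded functional $m_0$ with $m_0(1)=1$. Hence, for $(p,s)$ near $0$, the map $F\mapsto TF/m_0(TF)$ is a $\frac12$-contraction of the set $\{m_0(F)=1,\ \|F-1\|_2\le1\}$ into itself. For $s=0$ its fixed point is an eigenvector close to $1$, on which $\mathsf{l}(p,0)$ does not vanish. Its eigenvalue is $\lambda(-p)^{1/2}$ on the torus and $\lambda(-p)$ on the interval.

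Take $s=p/(\beta k)$. For fixed $J$, the $J$ leftmost operators in $A_{k-j}$ converge to $T(p,0)$, and the remaining ones affect the normalized vector by $O(2^{-J})$. So this vector converges to the fixed point, and $A_{k-j}/A_{k-j-1}$ converges to the eigenvalue, uniformly in $p$. The second assertion follows.
\end{proof}

\section{Fusion of the spectral variables}\label{Section5}

We now send $s$ to $0$ in \eqref{Eq.Integral} with the number of variables fixed. Define $b_n(s)$ by the identity of formal power series
\begin{equation}\label{Eq.b}
\sum_{n\ge1}b_n(s)z^n=\beta^2s\,\log\sum_{k\ge0}a_k(s)z^k.
\end{equation}

\begin{lemma}\label{Lem.Fusion}
Each $b_n(s)$ has a finite limit $b_n(0)$ as $s\downarrow0$. The series $b(z)=\sum_nb_n(0)z^n$ satisfies
\begin{equation}\label{Eq.Fusion}
z\partial_zb=\av{U_z},\qquad\partial_Lb=-\frac\beta2\av{y^2U_z}.
\end{equation}
\end{lemma}

\begin{proof}
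We work at a fixed order in $z$, so all sums below are finite and constants may depend on this order. We assume $s\in(0,1]$.

\step{1} We first expand $D_s$. A permutation splits into cycles, and the union of two perfect matchings splits into cycles of even length. For a determinant with kernel $A$, cycles of length $m$ carry the weight $\frac{(-1)^{m-1}}m\mathrm{tr}A^m$. For $\mathrm{Pf}A\cdot\mathrm{Pf}\bar A$, cycles of length $2m$ carry the weight $-\frac1{2m}\mathrm{tr}(A\bar A)^m$.

Call a vector $\eta\in\R^{\beta m}$, with cyclic indices, a \emph{cluster of size $m$}. Its \emph{points} are $y_j=\eta_j$ on the torus, and $y_j=(-1)^{j-1}\eta_j$ on the interval. In these variables the cycle weights take the same form in both geometries. Including the smooth factors internal to a cycle, they are given by the measure
\[
\mu_s(d\eta)=\frac{(-1)^{m-1}z^m}{\beta m}\,\omega_s(\eta)\prod_{j=1}^{\beta m}\frac{d\eta_j}{2\pi(s+\im(\eta_j-\eta_{j+1}))}
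\]
on clusters of all sizes, where
\[
\omega_s(\eta)=\prod_j(\eta_j+\eta_{j+1})^{\beta-1}w_s(y_j)\prod_{i<j}e^{g_s(y_i,y_j)}.
\]
Two clusters interact through $J_s(\eta,\eta')=\sum_{i,j}g_s(y_i,y_j')$. Lemma \ref{Lem.Integral} gives
\[
\sum_ka_k(s)z^k=\sum_{n\ge0}\frac1{n!}\int\prod_{i<j}e^{J_s(\eta^i,\eta^j)}\prod_{i=1}^n\mu_s(d\eta^i).
\]
Write $e^{J}=1+(e^J-1)$ and expand over graphs. Taking the logarithm retains the connected ones. Thus \eqref{Eq.b} equals
\begin{equation}\label{Eq.Mayer}
\sum_{n\ge1}\frac1{n!}\sum_{\mathsf{G}}\int(\beta^2s)^{1-n}\prod_{\{i,j\}\in\mathsf{G}}\big(e^{J_s(\eta^i,\eta^j)}-1\big)\prod_{i=1}^n\beta^2s\,\mu_s(d\eta^i),
\end{equation}
where $\mathsf{G}$ runs over the connected graphs on $\{1,\dots,n\}$.

\step{2} Consider a single cluster, and substitute $\eta_j=y+sx_j$ with $x_1=0$. Then
\[
\beta^2s\,\mu_s(d\eta)=\frac{(-1)^{m-1}\beta z^m}{m}\,\omega_s(\eta)\,\frac{dy}{2\pi}\,\sigma(dx),\qquad\sigma(dx)=\prod_{j=1}^{\beta m}\frac1{1+\im(x_j-x_{j+1})}\prod_{j=2}^{\beta m}\frac{dx_j}{2\pi}.
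\]
Put $X=\sum_j|x_j-x_{j+1}|$. We claim that
\begin{equation}\label{Eq.Sigma}
\int(1+X)^\vartheta\,d|\sigma|<\infty\ \text{ for }\vartheta\in[0,1),\qquad\int d\sigma=\frac1{\beta m}.
\end{equation}
This is trivial if $M=\beta m$ equals $1$. Otherwise the first integral is bounded by a multiple of the convolution, evaluated at $0$, of $(1+|x|)^{\vartheta-1}$ with $M-1$ copies of $(1+|x|)^{-1}$. The former function lies in $L^q$ for all large finite $q$ and the latter in $L^q$ for all $q>1$, so Young's inequality applies. Since $(1+\im x)^{-1}$ is the Fourier transform of $e^{-t}\mathbf{1}\{t>0\}$, the second integral is $\int_0^\infty e^{-Mt}dt$.

Stirling's formula gives $|G_s(y)|\le C(1+|y|)$, and hence $|\omega_s(\eta)|\le Ce^{-c|\eta|^2}$. For fixed $y,x$ we have
\begin{equation}\label{Eq.Omega}
\lim_{s\downarrow0}\omega_s(\eta)=W(y)^m.
\end{equation}
This is clear on the torus. On the interval, $m$ points tend to $y$ and $m$ points to $-y$. The $m(m-1)$ pairs on the same side each contribute $e^{G_0(2y)}$, and the $m^2$ opposite pairs each contribute $e^{-G_0(2y)}$. The limit is thus $\big(4y^2e^{-G_0(2y)}w_0(y)w_0(-y)\big)^m=W(y)^m$.

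\step{3} We turn to the interaction. The function $G_s(y)$ is even in $y$, its second derivatives in $(s,y)$ are bounded, and $\partial_sG_s|_{s=0}=\kappa$. On the torus $J_0=0$. On the interval $g_0$ is odd in each variable and has a bounded mixed derivative, so
\[
|J_0(\eta,\eta')|=\Big|\sum_{i,j}(-1)^{i+j}g_0(\eta_i,\eta_j')\Big|\le Cs^2XX'.
\]
It follows that for fixed $y,x,y',x'$
\begin{equation}\label{Eq.Edge}
\lim_{s\downarrow0}\frac{e^{J_s(\eta,\eta')}-1}{\beta^2s}=mm'\,\bar\kappa(y,y'),
\end{equation}
where $\bar\kappa(y,y')$ is $\kappa(y-y')$ on the torus and $\frac12(\kappa(y-y')+\kappa(y+y'))$ on the interval. It also follows that
\begin{equation}\label{Eq.EdgeBound}
|e^{J_s(\eta,\eta')}-1|\le\min\big(1,\,s(1+sXX')\big)\,e^{C(1+|\eta|+|\eta'|)}.
\end{equation}

We now find a dominating function for \eqref{Eq.Mayer}. Fix a spanning tree of $\mathsf{G}$ and a root. For edges outside the tree use the first option in the minimum. For a tree edge with parent $i$ and child $j$ use the second, together with $1+sX^iX^j\le C(1+|\eta^i|)(1+X^j)$. This yields
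\[
s^{1-n}\prod_{\{i,j\}\in\mathsf{G}}|e^{J_s(\eta^i,\eta^j)}-1|\le e^{C\sum_i(1+|\eta^i|)}\prod_{j\ne\mathrm{root}}(1+X^j).
\]
Taking the geometric mean over the $n$ choices of root replaces the last product by $\prod_j(1+X^j)^{1-1/n}$. This is integrable by \eqref{Eq.Sigma}, and the exponential factor is absorbed by the Gaussian bound on $\omega_s$.

So dominated convergence applies. By \eqref{Eq.Edge}, graphs with more than $n-1$ edges contribute nothing in the limit. Using \eqref{Eq.Sigma} and \eqref{Eq.Omega}, we obtain
\begin{equation}\label{Eq.Trees}
b(z)=\sum_{n\ge1}\frac1{n!}\sum_{\mathsf{T}}\sum_{m_1,\dots,m_n\ge1}\int_{\R^n}\prod_{\{i,j\}\in\mathsf{T}}m_im_j\,\kappa(y_i-y_j)\prod_{i=1}^n\frac{(-1)^{m_i-1}(zW(y_i))^{m_i}}{m_i^2}\frac{dy_i}{2\pi},
\end{equation}
where $\mathsf{T}$ runs over the trees on $\{1,\dots,n\}$. We have replaced $\bar\kappa$ by $\kappa$. This is allowed because $W$ and $\kappa$ are even, so we may change the signs of all variables on one side of an edge.

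\step{4} Let $\mathsf{t}(m,y)$ be the generating series of these weighted trees with a marked vertex of type $(m,y)$, and put $U(y)=\sum_mm\,\mathsf{t}(m,y)$. Removing the marked vertex leaves an unordered collection of marked trees. Therefore
\[
\mathsf{t}(m,y)=\frac{(-1)^{m-1}(zW(y))^m}{m^2}\,e^{m(\kappa*U)(y)}.
\]
Multiplying by $m$ and summing shows that $U$ solves \eqref{Eq.TBA} as a formal series. That equation determines the coefficients recursively, so $U$ is the Taylor series of $U_z$. Finally, applying $z\partial_z$ to \eqref{Eq.Trees} marks a vertex with the factor $m$. Applying $\partial_L$ marks a vertex with the factor $m\,\partial_L\log W=-m\beta y^2/2$. This proves \eqref{Eq.Fusion}.
\end{proof}

\section{Proofs of the main results}\label{Section6}

\subsection{Proof of Theorem \ref{Thm.Exist}}

Existence of the limit is part of Lemma \ref{Lem.Eigen}. Analyticity follows from $\Lambda(0)=0$, Theorem \ref{Thm.Velocity} and Step 4 of its proof. The G\"artner--Ellis theorem then gives the large deviation principle. For the cumulants we need control at complex $\gamma$. We get it from the contraction of Hilbert's projective metric $\mathsf{d}$, a standard tool in the ergodic theory of this equation, cf.\ \cite{Sin91,Par22}.

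For a probability measure $\mu$ on $I$, let $M_t(\mu)$ be the total mass of $\mu Z_{0,t}$, and put $\mu_t=\mu Z_{0,t}/M_t(\mu)$. Define $\mathcal{T}_t^\gamma F(\mu)=\E[M_t(\mu)^\gamma F(\mu_t)]$ on the Banach space $\mathcal{B}$ of bounded measurable functions that are Lipschitz for $\mathsf{d}$. By Lemma \ref{Lem.Moments} and the symmetry of the propagator, $\sup_\mu|\log M_t(\mu)|$ has all exponential moments, uniformly for $t\le1$. Both $|\log M_t(\mu)-\log M_t(\mu')|$ and $\mathsf{d}(\mu_t,\mu_t')$ are at most $\mathsf{d}(\mu,\mu')$. Hence $\mathcal{T}_t^\gamma$ is an entire family of operators on $\mathcal{B}$, locally bounded in $\gamma$ uniformly for $t\le1$.

Since $Z_{0,1}$ is continuous and positive, the image of $\mu\mapsto\mu_1$ has an almost surely finite diameter $D$. By Birkhoff's theorem \cite{Bir57}, this map contracts $\mathsf{d}$ by the factor $\tanh(D/4)$. Choosing $C$ with $\mathbb{P}(D>C)\le\frac12$, we get
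\[
\mathrm{Lip}(\mathcal{T}_1^0F)\le\E[\tanh(D/4)]\,\mathrm{Lip}(F),\qquad\mathrm{osc}(\mathcal{T}_1^0F)\le\tfrac12\mathrm{osc}(F)+C\,\mathrm{Lip}(F).
\]
So $1$ is a simple eigenvalue of $\mathcal{T}_1^0$, and the rest of the spectrum lies in a smaller disc. For small complex $\gamma$ the same holds for $\mathcal{T}_1^\gamma$, with an analytic top eigenvalue $e^{\tilde\Lambda(\gamma)}$.

Write $t=n+r$ with $n$ an integer and $r\in[0,1)$. By symmetry of the propagator,
\[
\E\big[e^{\gamma h_t^f(x)}\big]=(\mathcal{T}_1^\gamma)^n\mathcal{T}_r^\gamma F_\gamma(\delta_x),\qquad F_\gamma(\mu)=\Big(\int e^fd\mu\Big)^\gamma.
\]
As $\gamma\to0$ we have $\mathcal{T}_r^\gamma F_\gamma\to1$ in $\mathcal{B}$, uniformly in $r$. Hence on a small disc $|e^{-n\tilde\Lambda(\gamma)}\E[e^{\gamma h_t^f(x)}]-1|\le\frac12$ for all $t$. It follows that $\tilde\Lambda=\Lambda$, and that $\log\E[e^{\gamma h^f_t(x)}]-t\Lambda(\gamma)$ is analytic and bounded on this disc, uniformly in $t$. Cauchy's estimates complete the proof. \qed

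\subsection{Proof of Theorem \ref{Thm.Main}}

By Lemma \ref{Lem.Ratio} each $b_n(s)$ is meromorphic at $0$, so by Lemma \ref{Lem.Fusion} it is analytic there. Applying $z\partial_z$ to \eqref{Eq.b} gives $\beta^2ks\,a_k=\sum_{n=1}^knb_na_{k-n}$. Divide by $a_k$ and put $s=p/(\beta k)$. We obtain the identity of power series in $p$
\[
\beta p=\sum_{n=1}^kn\,b_n(s)\,r_k(s)r_{k-1}(s)\cdots r_{k-n+1}(s).
\]
Every $r_j$ vanishes at $0$, so the coefficient of $p^M$ involves only the terms with $n\le M$. We may therefore let $k\to\infty$ in each coefficient. Lemmas \ref{Lem.Ratio} and \ref{Lem.Fusion} give
\begin{equation}\label{Eq.p}
\beta p=B(z(p)),\qquad\text{where }B(z)=z\partial_zb(z)=\av{U_z}.
\end{equation}

Differentiating \eqref{Eq.p} in $p$ and in $L$ gives $B_z\,\partial_pz=\beta$ and $B_z\,\partial_Lz=-B_L$, where subscripts denote partial derivatives. Together with \eqref{Eq.zL}, these imply
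\[
\frac{d}{dp}\big[(\partial_Lb)(z(p))\big]=\frac{B_L}{z}\,\partial_pz=-\beta\,\partial_L\log z=\beta^2\big(\Lambda'(-p)+1/24\big).
\]
Integrating from $p=0$ and using \eqref{Eq.Fusion}, we find $\Lambda(-p)=\frac p{24}+\frac1{2\beta}\av{y^2U_{z(p)}}$. Since $z'(0)\ne0$, this and \eqref{Eq.p} prove \eqref{Eq.Main} for all $z$ near $0$.

For small $z>0$ the solution $U_z$ is also the one in Lemma \ref{Lem.TBA}(b). Along that family both sides of \eqref{Eq.Main} are real-analytic in $\gamma\in(-\infty,0)$. They agree near $0$, and hence everywhere. \qed

\subsection{Proof of Theorem \ref{Thm.LargeL}}

Recall that $|\Gamma(u+\im y)|^2=\Gamma(u)^2\prod_{n\ge0}(1+y^2/(u+n)^2)^{-1}$ and $|\Gamma(2\im y)|^{-2}=2y\sinh(2\pi y)/\pi$. Thus a constant multiple $W_L(y)$ of $W(y/\sqrt L)$ converges locally uniformly to $W_\infty(y)$, and is bounded by $Ce^{-y^2/2}$. After rescaling $z$, the function $\tilde U(y)=U(y/\sqrt L)$ solves \eqref{Eq.TBA} with $W_L$ and $\kappa_L(y)=L^{-1/2}\kappa(y/\sqrt L)$ in place of $W$ and $\kappa$. Theorem \ref{Thm.Main} becomes
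\[
g=-\frac1\beta\av{\tilde U},\qquad L^{3/2}\Lambda(g/\sqrt L)+\frac{gL}{24}=\frac1{2\beta}\av{y^2\tilde U}.
\]

We have $|\kappa_L(y)|\le CL^{-1/2}(1+|y|)$. The contraction argument for Lemma \ref{Lem.TBA}(a) therefore works on a disc in $z$ that does not depend on $L$. On this disc $\tilde U\to\log(1+zW_\infty)$ in $\mathcal{X}$, uniformly in $z$. Since $\av{W_\infty}>0$, the maps $z\mapsto g$ are invertible near $0$ uniformly in $L$. This proves the convergence for complex $g$ near $0$, and hence that of the derivatives.

Now fix $g<0$. As $\kappa$ is Lipschitz, we can write $\tilde U=\log(1+z_LW_Le^{E_L})$ with $z_L>0$ and $|E_L(y)|\le C|g||y|/L$. The increasing functions $z\mapsto\av{\log(1+zW_Le^{E_L})}$ converge to $\av{\log(1+zW_\infty)}$, which increases strictly from $0$ to $\infty$. So $z_L$ converges to the parameter $z$ corresponding to $g$, and dominated convergence finishes the proof. \qed

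\appendix
\section{The integral equation}\label{SectionA}

We prove Lemma \ref{Lem.TBA}. The integral representation of $\psi$ gives
\[
\kappa(y)=\kappa(0)+2\int_0^\infty\frac{1-\cos(yt)}{e^t-1}\,dt.
\]
Hence $\kappa$ is Lipschitz, and
\begin{equation}\label{Eq.Negative}
\av{V\,\kappa*V}\le0\quad\text{for real }V\in\mathcal{X}\text{ with }\av{V}=0.
\end{equation}
We have $|\kappa*U(y)|\le C\|U\|_{\mathcal{X}}(1+|y|)$, and $W$ has Gaussian decay. So $U\mapsto We^{\kappa*U}$ is an entire map of $\mathcal{X}$ that is bounded on balls. For small $|z|$ the right side of \eqref{Eq.TBA} is then an analytic contraction of the unit ball, which proves (a).

For (b), let $(z,U)$ and $(z',U')$ be solutions with the same $P$. For $y\ne0$,
\[
\log(e^U-1)-\log(e^{U'}-1)=\log(z/z')+\kappa*(U-U').
\]
Multiply by $U-U'$ and integrate. The left side is positive unless $U=U'$, and the right side is nonpositive by \eqref{Eq.Negative}. This gives uniqueness.

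The set of $P>0$ for which a solution exists is nonempty by (a). We show that it is open and closed. The linearization of the system in $(U,\log z)$ is
\[
(V,c)\mapsto\big(V-(1-e^{-U})(\kappa*V+c),\ \av{V}\big).
\]
By the Arzel\`a--Ascoli theorem, this is a compact perturbation of the identity on $\mathcal{X}\times\R$. If $(V,c)$ lies in its kernel, then $\av{(1-e^{-U})(\kappa*V+c)^2}=\av{V\,\kappa*V}\le0$, which forces $V=0$ and $c=0$. The analytic implicit function theorem now gives openness and analyticity in $P$.

Finally, suppose that $(z_n,U_n)$ are solutions with $\av{U_n}\to P>0$. Write $U_n=\log(1+z_n'We^{E_n})$, where $E_n=\kappa*U_n-(\kappa*U_n)(0)$. Since $U_n\ge0$, the functions $E_n$ are uniformly Lipschitz. The value of $\av{U_n}$ then keeps $z_n'$ in a compact subset of $(0,\infty)$. Along a subsequence $U_n$ converges in $\mathcal{X}$ and $z_n$ converges in $(0,\infty)$, and the limit is a solution for $P$. \qed

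\begin{thebibliography}{99}

\bibitem{Bar24} G.~Barraquand, \emph{Integral formulas for two-layer Schur and Whittaker processes}, preprint (2024).

\bibitem{BCY24} G.~Barraquand, I.~Corwin, and Z.~Yang, \emph{Stationary measures for integrable polymers on a strip}, Invent. Math. \textbf{237} (2024).

\bibitem{BLD22} G.~Barraquand and P.~Le Doussal, \emph{Steady state of the KPZ equation on an interval and Liouville quantum mechanics}, Europhys. Lett. \textbf{137} (2022).

\bibitem{BLD25} G.~Barraquand and P.~Le Doussal, \emph{Large time cumulants of the KPZ equation on an interval}, preprint (2025).

\bibitem{BG97} L.~Bertini and G.~Giacomin, \emph{Stochastic Burgers and KPZ equations from particle systems}, Comm. Math. Phys. \textbf{183} (1997).

\bibitem{Bir57} G.~Birkhoff, \emph{Extensions of Jentzsch's theorem}, Trans. Amer. Math. Soc. \textbf{85} (1957).

\bibitem{Bou14} J.-E.~Bourgine, \emph{Confinement and Mayer cluster expansions}, Internat. J. Modern Phys. A \textbf{29} (2014).

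\bibitem{BD00} \'E.~Brunet and B.~Derrida, \emph{Probability distribution of the free energy of a directed polymer in a random medium}, Phys. Rev. E \textbf{61} (2000).

\bibitem{BKWW23} W.~Bryc, A.~Kuznetsov, Y.~Wang, and J.~Weso{\l}owski, \emph{Markov processes related to the stationary measure for the open KPZ equation}, Probab. Theory Related Fields \textbf{185} (2023).

\bibitem{HDZ25} A.~Contreras Hip, S.~Das, and A.~Zitridis, \emph{Fluctuation exponents of the open KPZ equation in the maximal current phase}, preprint (2025).

\bibitem{CK24} I.~Corwin and A.~Knizel, \emph{Stationary measure for the open KPZ equation}, Comm. Pure Appl. Math. \textbf{77} (2024).

\bibitem{CS18} I.~Corwin and H.~Shen, \emph{Open ASEP in the weakly asymmetric regime}, Comm. Pure Appl. Math. \textbf{71} (2018).

\bibitem{CT20} I.~Corwin and L.-C.~Tsai, \emph{SPDE limit of weakly inhomogeneous ASEP}, Electron. J. Probab. \textbf{25} (2020).

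\bibitem{DS25} S.~Das and C.~Serio, \emph{The half-space KPZ line ensemble and its scaling limit}, arXiv:2506.07939.

\bibitem{DA99} B.~Derrida and C.~Appert, \emph{Universal large-deviation function of the Kardar--Parisi--Zhang equation in one dimension}, J. Stat. Phys. \textbf{94} (1999).

\bibitem{DL98} B.~Derrida and J.~L.~Lebowitz, \emph{Exact large deviation function in the asymmetric exclusion process}, Phys. Rev. Lett. \textbf{80} (1998).

\bibitem{DSY26} E.~Dimitrov, C.~Serio, and Z.~Yang, \emph{The pinned half-space Airy line ensemble}, arXiv:2601.04546.

\bibitem{DGK23} A.~Dunlap, Y.~Gu, and T.~Komorowski, \emph{Fluctuation exponents of the KPZ equation on a large torus}, Comm. Pure Appl. Math. \textbf{76} (2023).

\bibitem{DGR} A.~Dunlap, Y.~Gu, and T.~Rosati, \emph{Invariant measures for the open KPZ equation: an analytic perspective}, preprint.

\bibitem{GLMV12} M.~Gorissen, A.~Lazarescu, K.~Mallick, and C.~Vanderzande, \emph{Exact current statistics of the asymmetric simple exclusion process with open boundaries}, Phys. Rev. Lett. \textbf{109} (2012).

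\bibitem{GK22} Y.~Gu and T.~Komorowski, \emph{High temperature behaviors of the directed polymer on a cylinder}, J. Stat. Phys. \textbf{186} (2022).

\bibitem{GK24} Y.~Gu and T.~Komorowski, \emph{KPZ on torus: Gaussian fluctuations}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{60} (2024).

\bibitem{Him24} Z.~Himwich, \emph{Stationary measure of the open KPZ equation through the Enaud--Derrida representation}, preprint (2024).

\bibitem{Laz13} A.~Lazarescu, \emph{Matrix ansatz for the fluctuations of the current in the ASEP with open boundaries}, J. Phys. A \textbf{46} (2013).

\bibitem{LM11} A.~Lazarescu and K.~Mallick, \emph{An exact formula for the statistics of the current in the TASEP with open boundaries}, J. Phys. A \textbf{44} (2011).

\bibitem{LP14} A.~Lazarescu and V.~Pasquier, \emph{Bethe Ansatz and Q-operator for the open ASEP}, J. Phys. A \textbf{47} (2014).

\bibitem{MY14} C.~Meneghelli and G.~Yang, \emph{Mayer-cluster expansion of instanton partition functions and thermodynamic Bethe ansatz}, J. High Energy Phys. (2014).

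\bibitem{Mue91} C.~Mueller, \emph{On the support of solutions to the heat equation with noise}, Stochastics Stochastics Rep. \textbf{37} (1991).

\bibitem{NS10} N.~Nekrasov and S.~Shatashvili, \emph{Quantization of integrable systems and four dimensional gauge theories}, XVIth International Congress on Mathematical Physics (2010).

\bibitem{OC12} N.~O'Connell, \emph{Directed polymers and the quantum Toda lattice}, Ann. Probab. \textbf{40} (2012).

\bibitem{OSZ14} N.~O'Connell, T.~Sepp\"al\"ainen, and N.~Zygouras, \emph{Geometric RSK correspondence, Whittaker functions and symmetrized random polymers}, Invent. Math. \textbf{197} (2014).

\bibitem{Par19} S.~Parekh, \emph{The KPZ limit of ASEP with boundary}, Comm. Math. Phys. \textbf{365} (2019).

\bibitem{Par22} S.~Parekh, \emph{Ergodicity results for the open KPZ equation}, preprint (2022).

\bibitem{Pro10} S.~Prolhac, \emph{Tree structures for the current fluctuations in the exclusion process}, J. Phys. A \textbf{43} (2010).

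\bibitem{Sch74} H.~H.~Schaefer, \emph{Banach lattices and positive operators}, Springer, 1974.

\bibitem{Sin91} Ya.~G.~Sinai, \emph{Two results concerning asymptotic behavior of solutions of the Burgers equation with force}, J. Stat. Phys. \textbf{64} (1991).

\bibitem{Spo20} H.~Spohn, \emph{Generalized Gibbs ensembles of the classical Toda chain}, J. Stat. Phys. \textbf{180} (2020).

\bibitem{Sta01} E.~Stade, \emph{Mellin transforms of $GL(n,\R)$ Whittaker functions}, Amer. J. Math. \textbf{123} (2001).

\bibitem{Sta02} E.~Stade, \emph{Archimedean $L$-factors on $GL(n)\times GL(n)$ and generalized Barnes integrals}, Israel J. Math. \textbf{127} (2002).

\end{thebibliography}

\end{document}
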